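\documentclass[a4paper,11pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bs}{\mathbb{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}

\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\ip}[2]{\left\langle #1, #2 \right\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{definition*}{Definition}

\numberwithin{equation}{section}

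\begin{document}

\title{Quasiregular ellipticity depends on the smooth structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that quasiregular ellipticity is not a topological invariant. There is a smooth manifold homeomorphic to $T^3\times\R$ which receives no nonconstant quasiregular mapping from $\R^4$, whichever Riemannian metric it is given. We deduce this from a uniformization theorem valid in all dimensions $n\geq 3$: if a Riemannian $n$-manifold admits a proper map of nonzero degree to $T^{n-1}\times\R$ and receives a nonconstant $K$-quasiregular mapping from $\R^n$, then its universal cover is a $K$-quasiconformal image of $\R^n$. No assumption is made on the geometry of the ends.
\end{abstract}

\maketitle

\section{Introduction}

By the uniformization theorem, an oriented surface has a conformal structure in which it receives a nonconstant holomorphic map from the plane if and only if it is homeomorphic to the sphere, the plane, the cylinder, or the torus. The existence of such a structure is therefore a topological property. We study the corresponding question for quasiregular mappings. A continuous mapping $f\colon N\to M$ between oriented Riemannian $n$-manifolds is \emph{$K$-quasiregular}, where $K\geq 1$, if $f\in W^{1,n}_{\loc}(N,M)$ and
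\[
\norm{Df}^n\leq KJ_f
\]
almost everywhere. A $K$-quasiregular homeomorphism is called \emph{$K$-quasiconformal}. Our general reference for these mappings is \cite{RI}.

\begin{definition*}
A connected and oriented smooth $n$-manifold $M$ is \emph{quasiregularly elliptic} if, for some Riemannian metric on $M$, there exists a nonconstant quasiregular mapping $\R^n\to M$.
\end{definition*}

The problem of recognizing these manifolds goes back to Gromov \cite{GR}, and the name is due to Bonk and Heinonen \cite{BH}. If $M$ is closed, then the choice of the metric is irrelevant. If $M$ is open, then the freedom to choose the metric is an essential part of the problem; see Pankka and Rajala \cite{PR} and Pankka, Rajala, and Wu \cite{PRW}.

The obstructions found so far are topological. For closed manifolds, they include the cohomological bounds of Bonk and Heinonen \cite{BH} and Prywes \cite{PRY}, and the embedding of the de Rham algebra into an exterior algebra due to Heikkil\"a and Pankka \cite{HP}. For open manifolds, there is the growth bound for the fundamental group in \cite{PR}. In dimensions $n\neq 4$, Sullivan's theorem \cite{SU} shows that quasiregular ellipticity of a closed manifold depends only on its homeomorphism type. In dimension four, homeomorphic manifolds need not be quasiconformally equivalent, by Donaldson and Sullivan \cite{DS}. Nevertheless, the classification of closed quasiregularly elliptic $4$-manifolds by Heikkil\"a and Pankka \cite{HP}, Piergallini and Zuddas \cite{PZ}, and Manin and Prywes \cite{MP} is a topological one. It leaves open whether a quasiregularly elliptic manifold can lose this property when its smooth structure is changed; see the discussion in \cite{MP}.

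Our main result shows that this can happen. We write $T^d=\R^d/\Z^d$. The flat cylinder $T^3\times\R$ is quasiregularly elliptic, since it is covered by $\R^4$.

\begin{thm}\label{mainResult}
There exists a smooth $4$-manifold $M$ homeomorphic to $T^3\times\R$ with the following property. For every Riemannian metric on $M$, every quasiregular mapping $\R^4\to M$ is constant.
\end{thm}

The manifold in Theorem \ref{mainResult} is open. We do not know whether there is a closed example, or an example homeomorphic to $\R^4$.

A quasiregular mapping may branch and have infinite degree, so the gauge theory of \cite{DS} does not apply to it directly. We obtain Theorem \ref{mainResult} from the following uniformization theorem, which replaces an arbitrary entire quasiregular mapping by a homeomorphism.

\begin{thm}\label{uniformization}
Let $n\geq 3$ and let $M$ be a connected and oriented Riemannian $n$-manifold which admits a proper map $M\to T^{n-1}\times\R$ of nonzero degree. Suppose that there exists a nonconstant $K$-quasiregular mapping $\R^n\to M$. Then $\pi_1(M)\cong\Z^{n-1}$ and there exists a $K$-quasiconformal homeomorphism from $\R^n$ onto the universal cover of $M$.
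\end{thm}

The metric in Theorem \ref{uniformization} need not be complete, and $M$ is not assumed to have finite topological type. The closest earlier result we know is the theorem of Luisto and Pankka \cite{LP} for closed manifolds: \emph{a closed quasiregularly elliptic $n$-manifold is aspherical if and only if its fundamental group has order of growth $n$.} Theorem \ref{uniformization} is a rigidity result of the same kind for open manifolds, and it also determines the quasiconformal type of the universal cover. It gives new topological obstructions in every dimension.

\begin{cor}
Let $n\geq 3$ and let $N$ be a closed, connected, and oriented $(n-1)$-manifold which admits a map $N\to T^{n-1}$ of nonzero degree. If $N\times\R$ is quasiregularly elliptic, then $N$ is homotopy equivalent to $T^{n-1}$.
\end{cor}

\begin{cor}
Let $n\geq 3$ and let $N$ be a closed, connected, and oriented $n$-manifold. If the connected sum $(T^{n-1}\times\R)\# N$ is quasiregularly elliptic, then $N$ is a homotopy sphere.
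\end{cor}

Both corollaries follow at once, since the manifold in question has fundamental group $\Z^{n-1}$ and a contractible universal cover.

\subsection*{Method of the proof of Theorem \ref{uniformization}; mappings of finite degree}

Let $M$ be as in Theorem \ref{uniformization}. Let $X$ be the Riemannian cover of $M$ corresponding to the kernel of the homomorphism $\pi_1(M)\to\pi_1(T^{n-1}\times\R)$, and let $\hX=X\cup\{\infty\}$ be its one-point compactification. We identify $\bs^n$ with $\R^n\cup\{\infty\}$. Given a domain $\Omega\subset\bs^n$, we call a continuous mapping $G\colon\Omega\to\hX$ \emph{$K$-quasimeromorphic} if it is $K$-quasiregular in the open set $G^{-1}X$. The points of $G^{-1}(\infty)$ are the \emph{poles} of $G$.

Let $\cG$ be the set of all nonconstant $K$-quasimeromorphic mappings $\bs^n\to\hX$. For $G\in\cG$, the restriction $G^{-1}X\to X$ is proper. Hence it has a degree $\deg G$, which is a positive integer. The proof has two steps. In the first one, we pass from infinite to finite degree.

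\begin{thm}\label{finiteDegree}
Under the assumptions of Theorem \ref{uniformization}, the set $\cG$ is not empty.
\end{thm}

Since the metric on the ends of $M$ is arbitrary, there are no uniform Sobolev or Poincar\'e inequalities on $X$, and the estimates used for closed targets are not available. Instead, we push cutoff functions forward to $X$, and we use them to construct a metric on a hypersurface which separates the ends of $M$. If the mapping had high multiplicity on most of its image, this metric would violate a theorem of Guth \cite{GU} on volumes of balls, whose constant depends only on the dimension.

In the second step, we remove the branching.

\begin{thm}\label{degreeOne}
Under the assumptions of Theorem \ref{uniformization}, there exists $G\in\cG$ with $\deg G=1$.
\end{thm}

We show that a mapping of minimal degree has small fibers over a separating hypersurface. Averaging over the fibers then shows that the degree divides one. This last argument is modeled on proofs of Newman's theorem \cite{NE}; see McAuley and Robinson \cite{MCR} for a version for finite-to-one open mappings.

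\subsection*{Organization of the article}

Section \ref{pushSection} contains the basic estimates for push-forwards of functions. In Section \ref{multiplicitySection}, we locate balls in which the multiplicity is bounded, and in Section \ref{finiteSection} we rescale these balls to prove Theorem \ref{finiteDegree}. Theorems \ref{degreeOne} and \ref{uniformization} are proved in Section \ref{minimalSection}. The example of Theorem \ref{mainResult} is given in Section \ref{exampleSection}.

\section{Push-forward of cutoff functions}\label{pushSection}

In this section, we fix the notation and record the analytic estimates we need. The assumptions of Theorem \ref{uniformization} are in force until the end of Section \ref{minimalSection}. We write $d=n-1$ and $\Gamma=\Z^d$.

Let $(x,t)\colon M\to T^d\times\R$ be a proper map of nonzero degree; we may take it to be smooth. Then $t$ is proper, and
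\begin{equation}\label{essential}
\text{the restriction of $x$ to each regular level set of $t$ has nonzero degree.}
\end{equation}
In particular, $x_\ast\pi_1(M)$ has finite index in $\pi_1(T^d)$. After lifting $x$ to a finite cover of the torus, we may assume that $x_\ast$ is surjective. Then $\pi\colon X\to M$ is the pull-back of the covering $\R^d\to T^d$, and its deck group is $\Gamma$. After an affine change of $t$, we may also assume that $[-1,1]$ consists of regular values. We denote $t\circ\pi$ again by $t$.

Let $F\colon\R^n\to X$ be a lift of the given nonconstant $K$-quasiregular mapping. We fix a closed smooth coordinate ball $A\subset X$ on which $\pi$ is injective. For a $K$-quasimeromorphic mapping $G\colon\Omega\to\hX$, we define a measure $\mu_G$ on $\Omega$ by
\[
\mu_G(S)=\frac{1}{\abs{A}}\int_{S\cap G^{-1}A}J_G=\frac{1}{\abs{A}}\int_A\#\left(S\cap G^{-1}(y)\right)\,\mathrm{d}y.
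\]
This measure is locally finite and has no atoms. If $G\in\cG$, then $\mu_G(\bs^n)=\deg G$.

A nonconstant quasiregular mapping is discrete, open, and sense-preserving by Reshetnyak's theorem, and the image of its branch set has measure zero. We denote the local index by $i(z,G)$. For nonconstant $G$ and $\varphi\in C_c(\Omega)$, the \emph{push-forward}
\[
G_\ast\varphi(y)=\sum_{z\in G^{-1}(y)}i(z,G)\varphi(z)
\]
is a continuous function on $X$. If $\varphi$ is smooth, then $G_\ast\varphi\in W^{1,n}_{\loc}(X)$, and its gradient is obtained almost everywhere by differentiating along the local inverses of $G$; see \cite[Chapter 14]{HKM}. These statements are local in $X$, so they are not affected by the poles.

\begin{lem}\label{pushLemma}
Let $G\colon\Omega\to\hX$ be a nonconstant $K$-quasimeromorphic mapping and let $\chi\in C_c^\infty(\Omega)$ be nonnegative. Then $w=(G_\ast\chi^n)^{1/n}$ is continuous, belongs to $W^{1,n}_{\loc}(X)$, and satisfies
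\[
\int_X\abs{\nabla w}^n\leq K^{n-1}\int_\Omega\abs{\nabla\chi}^n.
\]
If $G$ has no poles in $\spt\chi$, then $w$ has compact support.
\end{lem}

\begin{proof}
The distortion inequality gives $\norm{(DG)^{-1}}^n\leq K^{n-1}/J_G$ almost everywhere. By H\"older's inequality,
\[
\abs{\nabla(w^n)(y)}\leq nw(y)^{n-1}\Bigg(K^{n-1}\sum_{z\in G^{-1}(y)}\frac{\abs{\nabla\chi(z)}^n}{J_G(z)}\Bigg)^{1/n}
\]
for almost every $y\in X$. The estimate follows by applying the chain rule and the change of variables formula to $(w^n+\varepsilon)^{1/n}$ and letting $\varepsilon\to 0$. The other claims are clear.
\end{proof}

We call $w$ the \emph{multiplicity function} of $\chi$, and we call $\int\abs{\nabla w}^n$ the \emph{energy} of $w$. The next lemma is the usual capacity estimate for continua.

\begin{lem}\label{capacityLemma}
Let $N$ be a connected Riemannian $n$-manifold, $B\subset N$ a closed coordinate ball, $L\subset N$ a compact set, and $\varepsilon>0$. There exists $c>0$ with the following property. If a continuous function $w\in W^{1,n}_{\loc}(N)$ vanishes on a subset of $B$ of measure at least $\abs{B}/2$, and $w\geq 1$ on a continuum in $L$ of diameter at least $\varepsilon$, then $w$ has energy at least $c$.
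\end{lem}

\begin{proof}
Let $D$ be a relatively compact smooth domain containing $B\cup L$. By the Poincar\'e inequality, $\norm{w}_{W^{1,n}(D)}\leq C\norm{\nabla w}_{L^n(D)}$. There is $r>0$, depending only on the data, for which the geodesic spheres of radii in $[r,2r]$ around a point of the continuum lie in $D$ and meet the continuum. By Fubini's theorem and Morrey's inequality in dimension $n-1$, the supremum of $w$ on one of these spheres is at most $C\norm{w}_{W^{1,n}(D)}$. This supremum is at least $1$.
\end{proof}

\begin{lem}\label{parabolicLemma}
The set $X\setminus F(\R^n)$ has measure zero. Moreover, there exist a nonempty open set $O\subset X$ and functions $\varphi_j\in C_c^\infty(X)$ for which $\varphi_j\geq 1$ on $O$ and the energy of $\varphi_j$ tends to zero.
\end{lem}

\begin{proof}
Let $\chi_j\in C_c^\infty(\R^n)$ be nonnegative functions which equal $1$ on $B^n(1)$ and whose energies tend to zero. Let $w_j$ be their multiplicity functions under $F$, and let $O=F(B^n(1))$. Then $w_j\geq 1$ on $O$, and the energy of $w_j$ tends to zero. By the Poincar\'e inequality, $\min\{w_j,1\}\to 1$ in $L^n_{\loc}(X)$. Since $w_j=0$ outside $F(\R^n)$, the first claim follows. For the second, we take smooth approximations of $2w_j$.
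\end{proof}

We fix a metric inducing the topology of the compact space $\hX$.

\begin{lem}\label{equicontinuityLemma}
For every $\varepsilon>0$ there exists $\delta\in(0,1)$ with the following property. If $G\colon B^n(1)\setminus\{0\}\to\hX$ is $K$-quasimeromorphic and $\mu_G$ has total mass at most $1/2$, then
\[
\diam G(B^n(\delta)\setminus\{0\})\leq\varepsilon.
\]
In particular, $G$ extends continuously to the origin.
\end{lem}

\begin{proof}
Suppose that two points of $B^n(\delta)\setminus\{0\}$ have images at distance greater than $\varepsilon$. Join them by a path in $B^n(\delta)\setminus\{0\}$. The image of this path contains a continuum of diameter at least $\varepsilon/4$ outside the $\varepsilon/4$-neighborhood of $\infty$. There exists a nonnegative $\chi\in C_c^\infty(B^n(1)\setminus\{0\})$ which equals $1$ on the path and has energy at most $C(n)(\log(1/\delta))^{1-n}$. Its multiplicity function is at least $1$ on the continuum. It vanishes on at least half of $A$, since $\mu_G$ has mass at most $1/2$. For $\delta$ small, this contradicts Lemmas \ref{pushLemma} and \ref{capacityLemma}.
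\end{proof}

\section{Bounded energy implies low multiplicity}\label{multiplicitySection}

In this section, we find balls in which $F$ covers a translate of $A$ a bounded number of times. The geometric input is the following theorem of Guth \cite{GU}: \emph{for every $d$ there exists $\varepsilon_d>0$ such that, if all balls of radius $R$ in a closed Riemannian $d$-manifold have volume at most $\varepsilon_dR^d$, then its Uryson $(d-1)$-width is at most $R$.} We use it in the following form.

\begin{lem}\label{guthLemma}
Let $Y$ be a closed and oriented Riemannian $d$-manifold, let $x\colon Y\to T^d$ be a smooth map of nonzero degree, and let $\widetilde Y\to Y$ be the pull-back of the covering $\R^d\to T^d$. Then $\widetilde Y$ contains a ball of radius $1/2$ and of volume greater than $2^{-d}\varepsilon_d$.
\end{lem}

\begin{proof}
Suppose not. For $k\geq 1$, the lift $x_k\colon\widetilde Y/k\Z^d\to\R^d/k\Z^d$ has nonzero degree on some component $Y_k$, and its Lipschitz constant does not depend on $k$. Balls in $Y_k$ are images of balls in $\widetilde Y$. Hence, by Guth's theorem, $Y_k$ has an open cover of multiplicity at most $d$ by sets of diameter at most $1$. For $k$ large, the images of these sets are small compared to the injectivity radius of $\R^d/k\Z^d$. Then $x_k|_{Y_k}$ is homotopic to a map which factors through the nerve of the cover. The nerve has dimension at most $d-1$, so the degree is zero. This is a contradiction.
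\end{proof}

For a nonnegative function $w$ on $X$, we write
\[
N(w)=\frac{1}{\abs{A}}\sum_{\gamma\in\Gamma}\int_{\gamma A}w^n.
\]
The next proposition says that a function of bounded energy can make $N(w)$ large only by spreading over many translates of $A$. In its proof, we use an equivariant map to the unit sphere of $\ell^2(\Gamma)$, in the manner of Besson, Courtois, and Gallot \cite{BCG}.

\begin{prop}\label{spreadingProposition}
For every $E>0$ and $\eta\in(0,1)$ there exists $\lambda=\lambda(n,E,\eta)>0$ with the following property. If $w_k\in W^{1,n}(X)$ are nonnegative functions with compact support and energy at most $E$, and $N(w_k)\to\infty$, then
\[
\limsup_{k\to\infty}\frac{N((w_k-\lambda)_+)}{N(w_k)}\leq\eta.
\]
\end{prop}

\begin{proof}
Let $\lambda>0$ and suppose that the conclusion fails. We show that $\lambda$ is bounded in terms of $n$, $E$, and $\eta$. By approximation, we may assume that the functions $w_k$ are smooth and have energy at most $2E$. Let $\zeta\colon\R\to[0,\infty)$ be a smooth function satisfying $\zeta=0$ on $(-\infty,\lambda/2]$, $0\leq\zeta'\leq 1$, and $\zeta(s)\geq s-\lambda$. We drop the index $k$ and write $u=\zeta\circ w$ and $N=N(w)$. Along a subsequence, $N(u)/N\to a^n$ for some $a$ with $\eta\leq a^n\leq 1$.

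Define compactly supported functions on $M$ by
\[
W=\Big(\sum_{\gamma\in\Gamma}(w\circ\gamma)^n\Big)^{1/n},\quad
U=\Big(\sum_{\gamma\in\Gamma}(u\circ\gamma)^n\Big)^{1/n},\quad
H=\Big(\sum_{\gamma\in\Gamma}\abs{\nabla w}^n\circ\gamma\Big)^{1/n}.
\]
Then $\abs{\nabla W}\leq H$ and $\abs{\nabla U}\leq H$ almost everywhere, and $\int_MH^n\leq 2E$. Let
\[
\psi=\left(\Big(\frac{W}{N^{1/n}}-1\Big)^2+\Big(\frac{U}{aN^{1/n}}-1\Big)^2\right)^{1/2}.
\]
The function $\psi$ is Lipschitz, it is smooth in $\{0<\psi<1\}$, and it equals $\sqrt2$ outside a compact set. Moreover,
\begin{equation}\label{psiGradient}
\abs{\nabla\psi}\leq\frac{2H}{(\eta N)^{1/n}},
\end{equation}
and on the set $\{\psi\leq 1/2\}$ we have
\begin{equation}\label{goodSet}
W\leq 2N^{1/n}\quad\text{and}\quad U\geq\tfrac12(\eta N)^{1/n}.
\end{equation}

The averages of $W^n$ and $U^n$ over $\pi A$ are $N$ and $N(u)$, respectively, and $N\to\infty$. Hence the Poincar\'e inequality shows that $\psi\to 0$ in $W^{1,n}(D)$ for every relatively compact smooth domain $D\supset\pi A$. We apply this to a domain containing the slab $\{\abs{t}\leq 1\}$, which is diffeomorphic to a product. By Fubini's theorem and Morrey's inequality in dimension $d$, for $k$ large there exists $\tau\in(-1,1)$ for which $\psi<1/4$ on $\{t=\tau\}$. If $s\in(1/4,1/2)$ is a regular value of $\psi$, then
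\[
Y_s=\{\psi=s\}\cap\{t>\tau\}
\]
is a closed hypersurface. Together with $\{t=\tau\}$, it bounds the compact set $\{\psi\leq s\}\cap\{t\geq\tau\}$. By \eqref{essential}, the map $x$ has nonzero degree on $Y_s$.

Next, we define a map $\Phi$ from $\pi^{-1}\{U>0\}$ to the unit sphere of $\ell^2(\Gamma)$ by
\[
\Phi(y)(\gamma)=\frac{u(\gamma y)^{n/2}}{U(\pi y)^{n/2}}.
\]
This map is of class $C^1$, and the operator norm $\norm{D\Phi}$ is $\Gamma$-invariant. By H\"older's inequality,
\[
\norm{D\Phi}\leq\frac{n}{2U^{n/2}}\Big(\sum_{\gamma\in\Gamma}(u^{n-2}\abs{\nabla u}^2)\circ\gamma\Big)^{1/2}\leq\frac{nH}{2U}.
\]
Together with \eqref{psiGradient}, \eqref{goodSet}, and the coarea formula, this gives
\[
\int_{1/4}^{1/2}\int_{Y_s}\norm{D\Phi}^d\,\mathrm{d}s\leq\int_{\{\psi\leq1/2\}}\norm{D\Phi}^d\abs{\nabla\psi}\leq\frac{2n^d}{\eta N}\int_MH^n\leq\frac{4n^dE}{\eta N}.
\]
Thus there exist a regular value $s$, a component $Y$ of $Y_s$ on which $x$ has nonzero degree, and a smooth function $\rho>\norm{D\Phi}$ on $Y$ for which $\int_Y\rho^d\leq 20n^dE/(\eta N)$. We multiply the induced metric of $Y$ by $\rho^2$. In the new metric,
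\begin{equation}\label{smallVolume}
\vol(Y)\leq\frac{20n^dE}{\eta N},
\end{equation}
and $\Phi$ is $1$-Lipschitz on each component of $\widetilde Y=\pi^{-1}Y$.

Let $B\subset\widetilde Y$ be a ball of radius $1/2$ and let $y\in B$. If also $\gamma y\in B$, then $\norm{\Phi(\gamma y)-\Phi(y)}\leq 1$, that is, $\ip{\Phi(\gamma y)}{\Phi(y)}\geq 1/2$. All the inner products $\ip{\Phi(\gamma y)}{\Phi(y)}$ are nonnegative. By the Cauchy--Schwarz inequality and \eqref{goodSet},
\begin{align*}
\sum_{\gamma\in\Gamma}\ip{\Phi(\gamma y)}{\Phi(y)}&=\Big(\sum_{\gamma\in\Gamma}\Phi(y)(\gamma)\Big)^2\leq\#\{\,\gamma\colon w(\gamma y)>\lambda/2\,\}\\
&\leq\frac{2^nW(\pi y)^n}{\lambda^n}\leq\frac{4^nN}{\lambda^n}.
\end{align*}
Hence $\pi|_B$ has multiplicity at most $2\cdot 4^nN/\lambda^n$. By \eqref{smallVolume},
\[
\vol(B)\leq\frac{40\cdot 4^nn^dE}{\eta\lambda^n}.
\]
Lemma \ref{guthLemma} now gives $\lambda^n\leq C(n)E/\eta$, as claimed.
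\end{proof}

We apply Proposition \ref{spreadingProposition} to the multiplicity functions of $F$ in doubling balls. The choice of these balls is Rickman's hunting lemma; see also \cite{BP}. For $\gamma\in\Gamma$, we abbreviate $\mu_\gamma=\mu_{\gamma^{-1}\circ F}$.

\begin{prop}\label{ballProposition}
There exists $m_0>0$ with the following property. For every $\delta\in(0,1/4)$ there exist $\gamma\in\Gamma$, $z\in\R^n$, and $r>0$ for which
\[
\mu_\gamma(B^n(z,2\delta r))\geq 2^{-n}\quad\text{and}\quad\mu_\gamma(B^n(z,r))\leq m_0.
\]
\end{prop}

\begin{proof}
The measure $\mu=\sum_\gamma\mu_\gamma$ is locally finite and has no atoms. By Lemma \ref{parabolicLemma}, each $\mu_\gamma$ has mass at least $1$, so $\mu(\R^n)=\infty$.

Let $D=D(n)$ be such that, for every ball $B$, the ball $4B$ is covered by $D$ balls of half the radius of $B$ with centers in $4B$. We claim that there are balls $B$ with $\mu(B)$ arbitrarily large and
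\begin{equation}\label{doubling}
\mu(4B)\leq D\mu(B).
\end{equation}
Indeed, if \eqref{doubling} fails, then one of the covering balls has larger measure than $B$. If this happened for all balls of measure at least $C$, then iteration would give balls of measure at least $C$ shrinking to a point. This is impossible, since $\mu$ has no atoms.

All cutoff functions below take values in $[0,1]$ and are obtained from two fixed functions by translation and scaling. By Lemma \ref{pushLemma}, their multiplicity functions under $F$ have energy at most $E=E(n,K)$. For such a function $w$, let $(w)_\gamma$ be its average over $\gamma A$. The Poincar\'e inequality in $A$ gives
\begin{equation}\label{cellPoincare}
\frac{1}{\abs{A}}\sum_{\gamma\in\Gamma}\int_{\gamma A}\abs{w-(w)_\gamma}^n\leq C_0,
\end{equation}
where $C_0$ depends only on $A$ and $E$. Let $\eta=2^{-n-3}/D$ and let $\lambda=\lambda(n,E,\eta)$.

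Let $B$ be a ball of radius $r$ satisfying \eqref{doubling}. Let $w$ be the multiplicity function of a cutoff function which equals $1$ on $3B$ and is supported in $4B$. Then $\mu(B)\leq N(w)\leq D\mu(B)$. If $\mu(B)$ is large enough, Proposition \ref{spreadingProposition} gives
\[
N((w-\lambda)_+)\leq 2\eta D\mu(B)=2^{-n-2}\mu(B).
\]
Let $\Gamma_0=\{\,\gamma\colon(w)_\gamma\leq 4\lambda\,\}$. For $\gamma\notin\Gamma_0$, we have
\[
w^n\leq 2^n(w-\lambda)_+^n+\abs{w-(w)_\gamma}^n
\]
on $\gamma A$, as one sees by separating the cases $w\geq 2\lambda$ and $w<2\lambda$. Hence $\sum_{\gamma\notin\Gamma_0}\mu_\gamma(B)\leq\mu(B)/4+C_0$. For $\mu(B)\geq 4C_0$, we obtain
\begin{equation}\label{lowMass}
\sum_{\gamma\in\Gamma_0}\mu_\gamma(B)\geq\tfrac12\mu(B).
\end{equation}
On the other hand, by \eqref{cellPoincare}, every $\gamma\in\Gamma_0$ satisfies
\begin{equation}\label{upperMass}
\mu_\gamma(3B)\leq\frac{1}{\abs{A}}\int_{\gamma A}w^n\leq 2^n((4\lambda)^n+C_0)=:m_0.
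\end{equation}

Cover $B$ by balls $B_1,\ldots,B_J$ of radius $\delta r$ with centers in $B$, where $J=J(n,\delta)$. Let $w_j$ be the multiplicity function of a cutoff function which equals $1$ on $B_j$ and is supported in $2B_j$. Then $w_j\geq 1$ on $F(B_j)$. Thus, if $(w_j)_\gamma<1/2$, we have
\[
\#(B_j\cap F^{-1}(y))\leq 2^n\abs{w_j(y)-(w_j)_\gamma}^n
\]
for every $y\in\gamma A$. If this were the case for all $j$ and all $\gamma\in\Gamma_0$, then \eqref{cellPoincare} and \eqref{lowMass} would give $\mu(B)\leq 2^{n+1}C_0J$. We choose $B$ so that $\mu(B)$ is larger than this. Then $(w_j)_\gamma\geq 1/2$ for some $j$ and some $\gamma\in\Gamma_0$, and Jensen's inequality gives $\mu_\gamma(2B_j)\geq 2^{-n}$. Let $z$ be the center of $B_j$. Since $B^n(z,r)\subset 3B$, the claim follows from \eqref{upperMass}.
\end{proof}

\section{Existence of mappings of finite degree}\label{finiteSection}

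In this section, we prove Theorem \ref{finiteDegree} by a rescaling argument of Zalcman--Miniowitz type \cite{MI}. We use two standard facts, both of which are local in the target. First, a locally uniform limit of $K$-quasiregular mappings is $K$-quasiregular, and the Jacobians converge weakly as measures \cite[Section VI.8]{RI}. Second, an isolated point is removable for continuous quasiregular mappings \cite[Section III.2]{RI}. By the first fact, if $K$-quasimeromorphic mappings $G_k$ converge locally uniformly to $G$, then $G$ is $K$-quasimeromorphic and $\mu_{G_k}\to\mu_G$ weakly. Here we also use that $\partial A$ has measure zero.

\begin{lem}\label{rescalingLemma}
Let $G_k\colon B^n(R_k)\to\hX$ be $K$-quasimeromorphic mappings, where $R_k\to\infty$. Suppose that
\[
\mu_{G_k}(B^n(1))\geq 2^{-n}\quad\text{and}\quad\mu_{G_k}(B^n(R_k))\leq m.
\]
Then there exist similarities $\sigma_k(z)=z_k+\rho_kz$ and $G\in\cG$ with $\deg G\leq m$ for which a subsequence of $G_k\circ\sigma_k$ converges to $G$ locally uniformly in $\R^n$.
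\end{lem}

\begin{proof}
Let $r=R_k/2$, which we may assume to be at least $2$. Let $\kappa$ be the infimum of $\rho/(r-\abs{z})$ over all pairs $(z,\rho)$ with $\abs{z}<r$, $0<\rho\leq r$, and $\mu_{G_k}(B^n(z,\rho))\geq 2^{-n}$. Then $\kappa\leq 1/r$. Also $\kappa>0$, since $\mu_{G_k}$ is finite and has no atoms. Choose such a pair $(z_k,\rho_k)$ with $\rho_k\leq 2\kappa s$, where $s=r-\abs{z_k}$. If $\abs{z-z_k}\leq s/2$, then
\[
\frac{\rho_k/8}{r-\abs{z}}\leq\frac{\rho_k}{4s}<\kappa,
\]
and hence $\mu_{G_k}(B^n(z,\rho_k/8))<2^{-n}$. Moreover, $s/(2\rho_k)\geq r/4\to\infty$.

By Lemma \ref{equicontinuityLemma}, the mappings $G_k\circ\sigma_k$ are equicontinuous on compact subsets of $\R^n$. Let $G\colon\R^n\to\hX$ be the limit of a subsequence. The measure $\mu_G$ gives mass at least $2^{-n}$ to the closed unit ball, so $G$ is nonconstant. Its total mass is at most $m$. In particular, the complement of a large ball has mass at most $1/2$. By Lemma \ref{equicontinuityLemma}, applied after an inversion, $G$ extends continuously to $\bs^n$. The extension belongs to $\cG$ and has degree at most $m$.
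\end{proof}

\begin{proof}[Proof of Theorem \ref{finiteDegree}]
We apply Proposition \ref{ballProposition} with $\delta\to 0$. The mappings
\[
z'\mapsto\gamma^{-1}F(z+2\delta rz'),\qquad\abs{z'}<\frac{1}{2\delta},
\]
satisfy the assumptions of Lemma \ref{rescalingLemma} with $m=m_0$.
\end{proof}

\section{Mappings of minimal degree}\label{minimalSection}

In this section, we prove Theorems \ref{degreeOne} and \ref{uniformization}. Let
\[
m=\min\{\,\deg G\colon G\in\cG\,\}\quad\text{and}\quad\cG_m=\{\,G\in\cG\colon\deg G=m\,\}.
\]
The set $\cG_m$ is invariant under postcomposition with elements of $\Gamma$ and under precomposition with M\"obius transformations. All M\"obius transformations are taken to preserve orientation.

\begin{lem}\label{poleLemma}
For $G\in\cG$, the compact set $P=G^{-1}(\infty)$ is totally disconnected.
\end{lem}

\begin{proof}
Let $O$ and $\varphi_j$ be as in Lemma \ref{parabolicLemma}, and extend $\varphi_j$ by zero to $\hX$. The function $(1-\varphi_j\circ G)_+$ equals $1$ near $P$ and vanishes on the nonempty open set $G^{-1}O$. Its energy is at most $K\deg G\int_X\abs{\nabla\varphi_j}^n$, which tends to zero. By Lemma \ref{capacityLemma}, the set $P$ contains no nondegenerate continuum.
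\end{proof}

Consequently, $P$ does not separate any domain in $\bs^n$, and every point of $P$ has arbitrarily small open neighborhoods $V$ with $\partial V\cap P=\emptyset$. For such $V$, the set $G(\partial V)$ is a compact subset of $X$. The number of preimages in $V$, counted with the local index, is constant on each component of $X\setminus G(\partial V)$. The same holds for the number of preimages outside $\overline V$.

Let $\Sigma=\{t=0\}\subset X$. Fix a compact connected set $Z\subset X$ which contains $A$, satisfies $\Sigma\subset\Gamma Z$, and meets its translates by the standard generators of $\Gamma$. Since $d\geq 2$, the group $\Gamma$ has one end. Hence, for every compact set $L\subset X$, all but finitely many of the sets $\gamma Z$ lie in a single component of $X\setminus L$. We denote this component by $X_L$. If $L\subset L'$, then $X_{L'}\subset X_L$.

\begin{lem}\label{principalLemma}
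Every $G\in\cG_m$ has a pole $q$ with the following property. For every neighborhood $V$ of $q$ there exists a compact set $L\subset X$ for which $G^{-1}X_L\subset V$.
\end{lem}

\begin{proof}
Let $q$ be an accumulation point of the sets $G^{-1}(\gamma A)$ as $\gamma\to\infty$ in $\Gamma$. Then $q$ is a pole, and we may assume that $q=0$. Let $V$ be a neighborhood of $q$ with no poles on its boundary, and let $m_V$ be the number of preimages in $V$ of a point of $X_{G(\partial V)}$. By the choice of $q$, we have $1\leq m_V\leq m$. It suffices to show that $m_V=m$.

Choose neighborhoods $V_k\subset B^n(1/k)$ of the same kind. For a suitable $\gamma_k\in\Gamma$, the ball $\gamma_kA$ lies in $X_{G(\partial V)}\cap X_{G(\partial V_k)}$. Then
\[
\mu_{\gamma_k^{-1}\circ G}(B^n(1/k))\geq m_{V_k}\geq 1\quad\text{and}\quad\mu_{\gamma_k^{-1}\circ G}(V)=m_V.
\]
Lemma \ref{rescalingLemma}, applied to the mappings $z\mapsto\gamma_k^{-1}G(z/k)$, gives an element of $\cG$ of degree at most $m_V$. By the minimality of $m$, we have $m_V=m$.
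\end{proof}

We call $q$ the \emph{principal pole} of $G$.

\begin{lem}\label{compactnessLemma}
For every sequence $G_k\in\cG_m$ there exist M\"obius transformations $\sigma_k$ for which a subsequence of $G_k\circ\sigma_k$ converges uniformly on $\bs^n$ to an element of $\cG_m$.
\end{lem}

\begin{proof}
After a dilation of the domain, the restrictions $G_k|_{B^n(k)}$ satisfy the assumptions of Lemma \ref{rescalingLemma}. The limit $G$ has degree at most $m$, so its degree is exactly $m$. Choose $R$ with $\mu_G(B^n(R))>m-1/2$. For $k$ large, the measure $\mu_{G_k\circ\sigma_k}$, whose total mass is $m$, gives mass at most $1/2$ to $\bs^n\setminus B^n(R)$. By Lemma \ref{equicontinuityLemma}, the sequence is also equicontinuous at $\infty$.
\end{proof}

For distinct points $p,p'\in\bs^n$, let $\sigma_{p,p'}$ be a M\"obius transformation which maps $p$ to $0$ and $p'$ to $\infty$. We define
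\[
\theta_{p,p'}=\frac{\sigma_{p,p'}}{\abs{\sigma_{p,p'}}}\colon\bs^n\setminus\{p,p'\}\to\bs^{n-1}\subset\R^n.
\]
This map is determined by $p$ and $p'$ up to a rotation of $\bs^{n-1}$. If $p$ and $p'$ tend to the same point $q$ and $Q\subset\bs^n\setminus\{q\}$ is compact, then
\begin{equation}\label{angleLimit}
\diam\theta_{p,p'}(Q)\to 0.
\end{equation}
To see this, we may take $q=0$. Up to an orthogonal transformation, $\theta_{p,p'}(z)$ is the direction of $\iota(z-p')-\iota(p-p')$, where $\iota(z)=z/\abs{z}^2$. The first term stays bounded on $Q$, while the second does not depend on $z$ and tends to infinity.

The next lemma makes precise the statement that the fibers over $\Sigma$ are small.

\begin{lem}\label{fiberLemma}
Let $G\in\cG_m$. There exist points $p^+,p^-\in G^{-1}X$ with $t(G(p^+))>0>t(G(p^-))$ for which
\[
\diam\theta_{p^+,p^-}(G^{-1}(y))\leq\tfrac12\quad\text{for every }y\in\Sigma.
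\]
\end{lem}

\begin{proof}
Let $\tau_j^+\to+\infty$ and $\tau_j^-\to-\infty$ be regular values of $t$. By \eqref{essential}, the level set $\{t=\tau_j^\pm\}\subset M$ has a component $Y_j^\pm$ on which $x$ has nonzero degree. Choose $y_j^\pm\in\pi^{-1}Y_j^\pm$ and $p_j^\pm\in G^{-1}(y_j^\pm)$.

We first observe that, for every compact $L\subset X$ and all sufficiently large $j$,
\begin{equation}\label{deepPoints}
\gamma y_j^\pm\in X_L\quad\text{for every }\gamma\in\Gamma.
\end{equation}
Indeed, for $j$ large, $\pi^{-1}Y_j^\pm$ does not meet $L$. The image of $\pi_1(Y_j^\pm)$ in $\Gamma$ is infinite, so the component of $\pi^{-1}Y_j^\pm$ through $\gamma y_j^\pm$ contains $\gamma'\gamma y_j^\pm$ for infinitely many $\gamma'\in\Gamma$. Join $\gamma y_j^\pm$ to $Z$ by a path. For all but finitely many $\gamma'$, the translate of this path by $\gamma'$ avoids $L$ and ends in $\gamma'Z\subset X_L$. This proves \eqref{deepPoints}.

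Suppose that none of the pairs $(p_j^+,p_j^-)$ has the required property. Since $\Sigma\subset\Gamma Z$, there exist $\gamma_j\in\Gamma$ for which
\begin{equation}\label{badFibers}
\diam\theta_{p_j^+,p_j^-}(G^{-1}(\gamma_jZ))>\tfrac12.
\end{equation}
By Lemma \ref{compactnessLemma}, we may assume that $G_j=\gamma_j^{-1}\circ G\circ\sigma_j$ converges uniformly to some $G_\infty\in\cG_m$, where the $\sigma_j$ are M\"obius transformations. Let $q$ be the principal pole of $G_\infty$. Since $G_\infty(q)=\infty$ and $Z$ is compact, there is a compact set $Q\subset\bs^n\setminus\{q\}$ which contains $G_j^{-1}Z$ for all large $j$.

We claim that $\sigma_j^{-1}(p_j^\pm)\to q$. Let $V$ be a small neighborhood of $q$ with no poles of $G_\infty$ on its boundary. Choose a compact set $L$ for which $G_\infty^{-1}X_L\subset V$ and $G_j(\partial V)\subset L$ for all large $j$. Fix $y\in X_L$. By uniform convergence, $G_j^{-1}(y)\subset V$ for all large $j$. The number of preimages under $G_j$ outside $\overline V$ is constant on $X_L$, so $G_j^{-1}X_L\subset V$. By \eqref{deepPoints}, we have $G_j(\sigma_j^{-1}(p_j^\pm))=\gamma_j^{-1}y_j^\pm\in X_L$ for $j$ large. The claim follows.

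Up to a rotation, $\theta_{p_j^+,p_j^-}\circ\sigma_j$ is the map $\theta_{p,p'}$ for $p=\sigma_j^{-1}(p_j^+)$ and $p'=\sigma_j^{-1}(p_j^-)$. Hence \eqref{angleLimit} contradicts \eqref{badFibers}.
\end{proof}

With these lemmas in hand, we can compute the minimal degree.

\begin{proof}[Proof of Theorem \ref{degreeOne}]
Let $G\in\cG_m$, let $P$ be its set of poles, and let $q$ be its principal pole. Let $p^\pm$ be as in Lemma \ref{fiberLemma}, and write $\sigma=\sigma_{p^+,p^-}$ and $\theta=\theta_{p^+,p^-}$. Since $\Sigma\subset\Gamma Z$, the fibers $G^{-1}(y)$ converge to $q$ as $y\to\infty$ in $\Sigma$. Therefore the set $S=G^{-1}\Sigma\cup\{q\}$ is compact, and the formulas
\[
b(y)=\frac1m\sum_{z\in G^{-1}(y)}i(z,G)\theta(z),\qquad b(\infty)=\theta(q)
\]
define a continuous map $b\colon\Sigma\cup\{\infty\}\to\R^n$. By Lemma \ref{fiberLemma},
\begin{equation}\label{closeOnBoundary}
\abs{b\circ G-\theta}\leq\tfrac12\quad\text{on }S.
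\end{equation}
In particular, $b$ has no zeros. By Tietze's theorem, we extend $b$ to a continuous map $\hX\to\R^n$.

If $C$ is a component of $\bs^n\setminus S$, then $C\setminus P$ is connected by Lemma \ref{poleLemma}, so $t\circ G$ has constant sign on it. Let $\Omega$ be the union of the components for which this sign is positive. Then $\partial\Omega\subset S$, $p^+\in\Omega$, and $p^-\notin\overline\Omega$. Hence $\sigma$ maps $\overline\Omega$ into $\R^n$ and $\deg(\sigma,\Omega,0)=1$. By \eqref{closeOnBoundary}, the linear homotopy from $\sigma$ to $b\circ G$ has no zeros on $\partial\Omega$. Thus
\[
\deg(b\circ G,\Omega,0)=1.
\]

Let $X^+=\{t>0\}\subset X$. The zero set of $b$ in $X^+$ is compact, since $b$ has no zeros on $\Sigma\cup\{\infty\}$. The map $b\circ G$ has no zeros on $P$, and $\Omega\setminus P=G^{-1}X^+$. The restriction $G\colon G^{-1}X^+\to X^+$ is proper and has degree $m$ over each component. By excision and the multiplicativity of the degree,
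\[
1=\deg(b\circ G,G^{-1}X^+,0)=m\deg(b,X^+,0).
\]
Hence $m=1$.
\end{proof}

It remains to show that the principal pole is the only pole.

\begin{proof}[Proof of Theorem \ref{uniformization}]
Let $G\in\cG$ have degree one, let $P$ be its set of poles, and let $q$ be its principal pole. Then $G\colon\bs^n\setminus P\to X$ is a $K$-quasiconformal homeomorphism. The mapping $G^{-1}\circ F\colon\R^n\to\bs^n$ is nonconstant and quasiregular, and it omits $P$. By Rickman's Picard theorem \cite[Theorem IV.2.1]{RI}, the set $P$ is finite.

We transport the action of $\Gamma$ to $\bs^n\setminus P$ by $G$. It extends to an action on $\bs^n$ by homeomorphisms, and a subgroup $\Gamma'$ of finite index fixes every point of $P$. Every compact subset of $X$ is contained in a compact connected set which meets $Z$. Hence, by Lemma \ref{principalLemma}, we have $\gamma z\to q$ as $\gamma\to\infty$ in $\Gamma$, locally uniformly in $z\in\bs^n\setminus P$.

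Suppose that there exists $e\in P\setminus\{q\}$. Let $V$ and $V'$ be round balls with disjoint closures, centered at $e$ and $q$, respectively, and satisfying $\overline V\cap P=\{e\}$. For all but finitely many $\gamma\in\Gamma'$, we have $\gamma(\partial V)\subset V'$. The connected set $\bs^n\setminus V'$ then avoids $\partial(\gamma V)$ and contains the point $e\in\gamma V$, so it is contained in $\gamma V$. Thus, for a fixed $z\in\bs^n\setminus(V'\cup P)$, we have $\gamma^{-1}z\in V$ for all these $\gamma$. This contradicts $\gamma^{-1}z\to q$.

Hence $P=\{q\}$. After a M\"obius transformation, $G$ is a $K$-quasiconformal homeomorphism $\R^n\to X$. In particular, $X$ is the universal cover of $M$ and $\pi_1(M)\cong\Gamma$.
\end{proof}

\section{An exotic cylinder}\label{exampleSection}

In this section, we prove Theorem \ref{mainResult}. Let $N_0$ be the closed and simply connected topological $4$-manifold with intersection form $E_8\oplus E_8$, whose existence is due to Freedman \cite{FR}. We use the following two results.

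The first is due to Donaldson and Sullivan \cite{DS}, who extended the gauge theoretic restrictions on definite intersection forms to quasiconformal manifolds: \emph{the manifold $N_0$ has no atlas with quasiconformal transition maps.}

The second is the classical construction of an exotic $\R^4$ from the K3 surface, which rests on Freedman's work \cite{FR}; see \cite[Chapter 1]{FU}: \emph{there exist a smooth manifold $R$ homeomorphic to $\R^4$, a smooth structure on the complement of a point $o\in N_0$, and a diffeomorphism $\phi$ from a punctured neighborhood of $o$ onto a neighborhood of the end of $R$ which carries the puncture to the end.}

Combining them in the usual way gives the following lemma.

\begin{lem}\label{exoticLemma}
There exists a relatively compact and simply connected domain $R_0\subset R$ which admits no locally quasiconformal embedding into $\bs^4$.
\end{lem}

\begin{proof}
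Let $B_0\subset N_0$ be a closed coordinate ball centered at $o$, so small that $B_0\setminus\{o\}$ lies in the domain of $\phi$. Then $\phi(\partial B_0)$ is a bicollared topological $3$-sphere in $R$. It bounds the compact set $B=R\setminus\phi(\operatorname{int}B_0\setminus\{o\})$. Let $R_0\supset B$ be a relatively compact domain homeomorphic to an open ball.

Suppose that $g\colon R_0\to\bs^4$ is a locally quasiconformal embedding. By Brown's Schoenflies theorem \cite{BR}, the set $B'=\bs^4\setminus g(\operatorname{int}B)$ is a closed topological ball. The map $g\circ\phi$ takes a bicollar of $\partial B_0$ onto a bicollar of $\partial B'$, and it takes the side in $B_0$ to the side in $B'$. We use it to glue a neighborhood of $N_0\setminus\operatorname{int}B_0$ to a neighborhood of $B'$. The result is obtained from $N_0$ by replacing a ball with a ball, so it is homeomorphic to $N_0$. The smooth charts of the two pieces form an atlas with locally quasiconformal transition maps. By compactness, $N_0$ has a finite quasiconformal atlas. This is a contradiction.
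\end{proof}

We now form the end sum
\[
M=(T^3\times\R)\,\natural\,R
\]
along a ray in $R$ whose tubular neighborhood avoids $\overline{R_0}$; see Gompf \cite{GO} for this operation. Since $R$ is homeomorphic to $\R^4$, the manifold $M$ is homeomorphic to $T^3\times\R$. Smoothings of this type were studied by Bi\v{z}aca and Etnyre \cite{BE}.

\begin{proof}[Proof of Theorem \ref{mainResult}]
The manifold $M$ contains an open set diffeomorphic to $R_0$. Since $R_0$ is simply connected, so does the universal cover $X$ of $M$. Suppose that, for some Riemannian metric on $M$, there exists a nonconstant quasiregular mapping $\R^4\to M$. A homeomorphism $M\to T^3\times\R$ is proper and has degree $\pm 1$. Hence, by Theorem \ref{uniformization}, there exists a quasiconformal homeomorphism $\R^4\to X$. Its inverse restricts to a locally quasiconformal embedding of $R_0$ into $\R^4$. This contradicts Lemma \ref{exoticLemma}.
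\end{proof}

\begin{rem}
The same argument applies to $(N\times\R)\,\natural\,R$ for every closed and oriented flat $3$-manifold $N$. Indeed, this manifold has a finite cover homeomorphic to $T^3\times\R$ which contains a copy of $R_0$, and a quasiregular mapping from $\R^4$ lifts to this cover. Thus each of the quasiregularly elliptic manifolds $N\times\R$ has a smooth structure which is not quasiregularly elliptic.
\end{rem}

\end{document}
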